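\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}}

\begin{document}
\title[Modified KdV on the half-line]{The Dirichlet Problem for the Modified KdV Equation on the Half-Line down to the Scaling Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the real modified Korteweg--de Vries equation, focusing or defocusing, on the right half-line with a nonhomogeneous Dirichlet condition. We prove local well-posedness for data in $H^s\times H^{(s+1)/3}$, $-1/2<s<1$, $s\ne1/2$. This lowers the known threshold $s=1/4$ to the scaling index. The solutions are global, for data of any size, if the boundary datum also lies in $H^r$ for some $r>2/3$. For $s\ge0$, we adjoin the solution on the whole line as an auxiliary variable, which makes nonlinear interpolation available even though the flow is not Lipschitz. For $s<0$, we use the Lax pair to bound the two unknown boundary traces and to show that the data determine them.
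\end{abstract}
\maketitle

\section{Introduction}
When long waves are generated at one end of a channel or of a plasma column, one knows the initial state of the medium and the signal imposed at that end. The natural model is a dispersive equation on a half-line with a nonhomogeneous boundary condition. If the leading nonlinear effect is cubic, it is the modified Korteweg--de Vries (mKdV) equation.

The boundary exchanges mass and energy with the interior, so the conservation laws are lost. This raises two questions: how rough may the data be, and can the forcing make a solution blow up?

\subsection{KdV-type equations on the line and on the half-line}
On the line, Kenig, Ponce and Vega \cite{KPV} solved mKdV by contraction in $H^s$, $s\ge1/4$. Below $1/4$ the flow is no longer uniformly continuous \cite{KPV2,CCT}. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} nevertheless proved global well-posedness for all $s>-1/2$, the full range allowed by scaling. They used the method of commuting flows \cite{KV} and conservation laws at low regularity \cite{KVZ,KT}.

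On the half-line, the low-regularity theory goes back to Bona, Sun and Zhang \cite{BSZ} and Colliander and Kenig \cite{CK}; for KdV see also \cite{Hol,Cav}. For mKdV, local well-posedness in $H^{1/4}\times H^{5/12}$ is proved in \cite{CK}. The global results of \cite{BL,CK} for higher power nonlinearities concern solutions in $H^1$ or smoother. We know of no well-posedness result in $H^s(\R_+)$ with $s<1/4$, even for zero boundary data. There is no reflection reducing the problem to the line, and the commuting flows do not respect the boundary condition. The Lax pair has been used for smooth solutions by Boutet de Monvel, Fokas and Shepelsky \cite{BFS}; see also \cite{Sak} on the evolution of Weyl functions. It involves two boundary traces that are not prescribed.

Our starting point is a device of Capistrano--Filho, Parada and da Silva \cite{CPS}. For KdV on a star graph, they enlarge the data by an auxiliary variable, the value at the vertex. The nonlinear interpolation method of Tartar \cite{Tar} and Bona and Scott \cite{BS} then applies on a pair of linear spaces. In their problem the obstruction to interpolation is a nonlinear compatibility condition. Here it is the failure of Lipschitz dependence, and the auxiliary variable that removes it is the entire solution on the line.

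\subsection{Problem formulation and functional framework}
For $\sigma=\pm1$ and real-valued $u$, we study
\begin{equation}\label{mkdv}
\begin{cases}
u_t+u_{xxx}+6\sigma u^2u_x=0,&x>0,\ t>0,\\
u(0,t)=h(t),&t>0,\\
u(x,0)=u_0(x),&x>0.
\end{cases}
\end{equation}
We write
\[
\mathsf w=u_{xx}+2\sigma u^3,\qquad g=u_x(0,\cdot),\qquad w=\mathsf w(0,\cdot).
\]
The equation reads $u_t+\mathsf w_x=0$ and is invariant under $u\mapsto u^\lambda=\lambda^{-1}u(x/\lambda,t/\lambda^3)$. We adopt the following conventions.
\begin{itemize}
\item[i.] $\D_s=H^s(\R_+)\times H^{(s+1)/3}(\R_+)$. A pair $d=(u_0,h)\in\D_s$ is \emph{$s$-compatible} if $s<1/2$, or if $s>1/2$ and $u_0(0)=h(0)$.
\item[ii.] \emph{Test data} are pairs in $C_c^\infty(\R_+)^2$. A solution is \emph{smooth} if it is $C^\infty$ in time with values in every $H^k(\R_+)$. Smooth solutions are unique, by the $L^2$ estimate for differences.
\item[iii.] For $|r|<1/2$, multiplication by the indicator of an interval is bounded on $H^r$ and $\dot H^r$, uniformly in the interval. In this range, functions on an interval are extended by zero.
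\item[iv.] Given $0<\gamma<1/12$, let $A=H^{\gamma+1/2}(\R)$ and $B=H^{\gamma-1/2}(\R)$. Let $\M$ be the space with norm $\sup_a\|f\|_{H^{\gamma+1/2}(a,a+1)}$. It is a Banach algebra that multiplies $A$ and $B$, and
\[
\Big|\int fv\Big|\le\|f\|_A\|v\|_B,\qquad \|f^2\|_A\lesssim\|f\|_\infty\|f\|_A,\qquad \|f\|_\M\lesssim\|f\|_\infty+\|f'\|_{B+L^\infty}.
\]
The norms of $f$ in $A_\lambda$, $\M_\lambda$, $B_\lambda$ are those of $f(\cdot/\lambda)$ in $A$, $\M$, and of $\lambda^{-1}f(\cdot/\lambda)$ in $B$. Thus
\[
\|f\|_{B_\lambda}^2=\lambda^{-2\gamma}\int(\lambda^2+\xi^2)^{\gamma-1/2}|\hat f|^2d\xi .
\]
\item[v.] For $I_j=(j,j+2)$ and $n=0,1$, put
\[
|v|_{n,j}=\|v\|_{C([0,T];H^n(I_j))}+\|v\|_{L^2(0,T;H^{n+1}(I_j))}.
\]
The spaces $\U_n$ and $\V_n$ have norms $\sup_{j\in\mathbb Z}|v|_{n,j}$ and $\sup_{j\ge0}e^j|v|_{n,j}$. We take $\U_0$ to be the closure of $\U_1$ in its norm. Let $\F_0=H^{1/3}(0,T)$ and $\F_1=\{f\in H^{2/3}(0,T):f(0)=0\}$.
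\item[vi.] For any of these couples and $0<s<1$, the subscript $s$ denotes the real interpolation space $(\cdot,\cdot)_{s,2}$. By \cite[Chapter~1]{LM}, $\F_s=H^{(s+1)/3}(0,T)$ for $s<1/2$, while for $s>1/2$ the condition $f(0)=0$ is added.
\end{itemize}

For $s<0$ the cubic term need not make sense at fixed time. As in \cite{HKV}, we therefore define solutions as limits.

\begin{definition}\label{def}
Let $s_-=\min(s,0)$. We call $u\in C([0,T];H^s(\R_+))$ \emph{the solution} of \eqref{mkdv} with data $d$ if the following holds. For every sequence of test data tending to $d$ in $\D_{s_-}$, the smooth solutions exist on $[0,T]$ from some index on and converge to $u$ in $C([0,T];H^{s_-})$.
\end{definition}

Test data are dense in $\D_{s_-}$, so there is at most one solution.

\subsection{Main results and structure of the article}
\begin{theorem}\label{local}
Let $\sigma=\pm1$ and $s\in(-\frac12,1)\setminus\{\frac12\}$. Every $s$-compatible $d\in\D_s$ has a neighborhood, among the $s$-compatible data, on which the solution of \eqref{mkdv} exists up to a common time $T>0$. On this neighborhood the data-to-solution map is continuous into $C([0,T];H^s(\R_+))$. For $s<0$ one may take any ball of $\D_s$ as the neighborhood.
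\end{theorem}

\begin{theorem}\label{global}
Let $\sigma$ and $s$ be as above and let $r>2/3$. If $d$ is $s$-compatible and $h\in H^r(\R_+)$, then the solution exists on $[0,T]$ for every $T>0$. On the set of such data, with the topology of $\D_s$, the data-to-solution map is continuous into $C([0,T];H^s(\R_+))$.
\end{theorem}

\begin{remark}
In the focusing case the threshold $-1/2$ cannot be lowered. As in \cite{KPV2}, consider the solitons $\lambda\operatorname{sech}(\lambda(x-1-\lambda^2t))$ with $\lambda\to\infty$. Their initial values tend to $\pi\delta_1$ in $H^s$ for $s<-1/2$, and their boundary values tend to $0$ in every Sobolev space. At each $t>0$ they tend to $0$ as distributions. Hence they have no limit in $C([0,T];H^s)$.
\end{remark}

Section~\ref{sec2} introduces the auxiliary variables and Section~\ref{sec3} contains the linear estimates. Theorem~\ref{local} is proved in Section~\ref{sec4}, by interpolation for $s\ge0$ and by a separate argument for $s<0$. Theorem~\ref{global} is proved in Section~\ref{sec5}. Section~\ref{sec6} states what remains open, and the appendix contains the interpolation lemma.

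\section{The auxiliary variables}\label{sec2}
\subsection{The Riccati variable}
The matrices
\[
\mathsf J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\mathsf K=\begin{pmatrix}0&1\\ \sigma&0\end{pmatrix},\qquad \mathsf L=\mathsf J\mathsf K
\]
anticommute pairwise. The mKdV equation is the compatibility condition of $\psi_x=\mathsf X\psi$ and $\psi_t=\mathsf T\psi$, where
\begin{equation}\label{lax}
\mathsf X=\tfrac\zeta2\mathsf J+u\mathsf L,\qquad
\mathsf T=-\big(\tfrac{\zeta^3}2+\sigma\zeta u^2\big)\mathsf J-(\zeta^2u+\mathsf w)\mathsf L-\zeta u_x\mathsf K.
\end{equation}
We work with the ratio $m=\psi_1/\psi_2$ for $\zeta$ in
\[
\Sigma=\{\zeta:0\le\arg\zeta\le5\pi/12,\ |\zeta|\ge1/4\}.
\]

\begin{lemma}\label{ric}
If $\zeta\in\Sigma$ and $\|u\|_{B_{|\zeta|}}$ is small, the equation
\begin{equation}\label{mx}
m_x=\zeta m+u(1+\sigma m^2)
\end{equation}
has a unique small solution $m=m[u]\in A_{|\zeta|}$. It is smooth in $u$ and holomorphic in $\zeta$, and
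\begin{equation}\label{mest}
\|m\|_{A_{|\zeta|}}\lesssim\|u\|_{B_{|\zeta|}},\qquad
\|m-(\p_x-\zeta)^{-1}u\|_{A_{|\zeta|}}\lesssim\|u\|_{B_{|\zeta|}}^3.
\end{equation}
If $u$ is a smooth solution on $\R$ or $\R_+$ that stays small in this sense, then on that set
\begin{gather}
m_t=-(\zeta^3+2\sigma\zeta u^2)m-(\zeta^2u+\mathsf w)(1+\sigma m^2)-\zeta u_x(1-\sigma m^2),\label{mt}\\
(um)_t+\p_x\big((\zeta^2u-\zeta u_x+\mathsf w)m+\zeta u^2\big)=0.\label{cons}
\end{gather}
\end{lemma}
\begin{proof}
The operator $(\p_x-\zeta)^{-1}f=-\int_x^\infty e^{\zeta(x-y)}f(y)\,dy$ maps $B_{|\zeta|}$ to $A_{|\zeta|}$ uniformly on $\Sigma$. The first assertions follow by contraction. The difference $y$ of the two sides of \eqref{mt} satisfies $y_x=(\zeta+2\sigma um)y$. Since $um\in L^1$ and $y$ is square integrable at $+\infty$, it vanishes. Identity \eqref{cons} follows from \eqref{mx} and \eqref{mt} by substitution.
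\end{proof}

Up to sign, $\int um\,dx$ is the logarithm of the transmission coefficient, the conserved quantity used in \cite{KVZ,KT,HKV}. For real $\zeta=\kappa$, set
\[
\theta=\int_0^m\frac{dy}{1+\sigma y^2},\qquad S=\frac m{1+\sigma m^2},\qquad\rho=mS,\qquad D=1-2\sigma\rho.
\]
As functions of $\theta$, these satisfy $S'=D$, $\rho'=2S$ and $D^2+4\sigma S^2=1$. Equations \eqref{mx}, \eqref{mt} and \eqref{cons} give
\begin{gather}
\theta_x=u+\kappa S,\qquad\theta_t=-\mathsf w-\kappa\mathcal I,\qquad
\mathcal I:=\kappa\theta_x+Du_x+2\sigma Su^2,\label{theta}\\
S_t+\mathcal I_x=0,\qquad\rho_t+\p_x(\kappa^2\rho-Du^2+2Su_x)=0.\label{laws}
\end{gather}

\subsection{The solution on the line}
We use the following theorem of \cite{HKV}. For $s>-1/2$ and either sign, the mKdV solution map $U_0\mapsto U$ on real Schwartz functions extends continuously from $H^s(\R)$ to $C([0,T];H^s(\R))$, for every $T$. We need it only for $0\le s<1$.

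\begin{proposition}\label{line}
For $0\le s<1$, the map $U_0\mapsto U$ is continuous from $H^s(\R)$ to $\U_s$.
\end{proposition}
\begin{proof}
Let $U$ be a Schwartz solution. Constants may depend on $T$ and on a bound for $\|U_0\|_2$. Kato's smoothing estimate \cite{Kato}, recalled in Lemma~\ref{cont} below, gives $\|U\|_{\U_0}\lesssim1$. For large $\kappa$, Lemma~\ref{ric} applies to $U$, and $|\theta|\lesssim e^{-\kappa|\cdot|}*|U|$. Put $z=\theta_x$. Then $|z|+\kappa|\theta|$ is bounded in $L^\infty_tL^2_x$, and, uniformly in $j$, in $L^4_tL^\infty(I_j)$ and $L^6_tL^6(I_j)$.

Substituting $U=z-\kappa S$ in \eqref{theta} gives the Calogero--Degasperis--Fokas equation
\[
\theta_t+z_{xx}+2\sigma z^3+6\sigma\kappa^2S^2z=0.
\]
Let $\Psi=\rho^2$, viewed as a function of $\theta$. Since $\Psi'''+4\sigma\Psi'=24SD$, the density $e=z^2-\sigma\kappa^2\Psi$ satisfies $e_t+e_{xxx}=\p_x(3z_x^2+q)$, where
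\[
q=-3\sigma z^4-\sigma\kappa^2\big(6S^2+\tfrac32\Psi''\big)z^2+6\kappa^4\int_0^\theta\Psi'S^2
=O(z^4+\kappa^2\theta^2z^2+\kappa^4\theta^6).
\]
Set $\delta_\kappa=\|z(0)\|_2+\kappa^{-1}$. The integral of $e$ is conserved, and
\[
\kappa^2\|\Psi\|_1\lesssim\kappa^2\|\theta\|_2^3\|z\|_2\lesssim\kappa^{-1}\|z\|_2.
\]
Hence $\|z(t)\|_2^2+\|e(t)\|_1\lesssim\delta_\kappa^2$. By the bounds above, $\int_0^T\!\int_{I_j}|q|\lesssim\delta_\kappa^2$ as well. Integrating the equation for $e$ against $\tanh(x-j)$ yields $\|z\|_{\U_0}\lesssim\delta_\kappa$.

From $S_x=Dz$ and $S_{xx}=Dz_x-4\sigma Sz^2$ we get $\|\kappa S\|_{\U_1}\lesssim\kappa\delta_\kappa$. By \eqref{mx} and $\|m\|_\infty^2\lesssim\kappa^{-1}$,
\[
\delta_\kappa\lesssim\|\p_x(\p_x-\kappa)^{-1}U_0\|_2+\kappa^{-1}.
\]
The splitting $U=z-\kappa S$ therefore gives the following inequality between $K$-functionals:
\begin{equation}\label{Kline}
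K(\kappa^{-1},U;\U_0,\U_1)\lesssim K(\kappa^{-1},U_0;L^2,H^1)+\kappa^{-1}.
\end{equation}

Now take Schwartz data converging in $L^2$. Then $\delta_\kappa\to0$ uniformly along the sequence as $\kappa\to\infty$. For fixed $\kappa$, the functions $S$ converge in $C([0,T];H^1)$, by \cite{HKV} and \eqref{mx}. So the solutions converge in $\U_0$. This proves the case $s=0$ and extends \eqref{Kline} to all $U_0\in L^2$. The case $s>0$ follows from Lemma~\ref{interp}(i).
\end{proof}

\section{The linear problem}\label{sec3}
\subsection{The Airy equation}
Let $\mathcal L(f,G)$ be the solution of $v_t+v_{xxx}=G_x$ on $x>0$, with $v(0,t)=f(t)$ and $v(x,0)=0$. The gain of a derivative under exponential weights goes back to \cite{Kato}.

\begin{lemma}\label{airy}
For $n=0,1$, and uniformly for bounded $T$,
\[
\|\mathcal L(0,G)\|_{\V_n}\lesssim\sup_{j\ge0}e^j\|G\|_{L^2(0,T;H^n(I_j))}.
\]
Moreover, $\mathcal L(\cdot,0)$ is bounded from $\F_n$ to $\V_n$.
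\end{lemma}
\begin{proof}
Let $f=0$ and $\varpi=e^{2\lambda x}$ with $\lambda\in\{\frac12,2\}$. For smooth forcing,
\begin{align*}
\tfrac d{dt}\textstyle\int\varpi v^2+3\int\varpi'v_x^2+v_x(0)^2&=\textstyle\int\varpi'''v^2-2\int G(\varpi v)_x,\\
\tfrac d{dt}\textstyle\int\varpi v_x^2+3\int\varpi'v_{xx}^2&\le Cv_x(0)^2+\textstyle\int\varpi'''v_x^2-2\int G_x(\varpi v_x)_x.
\end{align*}
By Gronwall's inequality and density, the norm of $e^{\lambda x}v$ in $C_tH^n\cap L^2_tH^{n+1}$ is controlled by $\|e^{\lambda x}G\|_{L^2H^n}$. Split $G$ smoothly into pieces supported in the intervals $\overline{I_i}$. To estimate on $I_j$, take $\lambda=\frac12$ if $i\ge j$ and $\lambda=2$ if $i<j$. This produces the summable factor $e^{-|i-j|/2}$.

Now let $G=0$, and extend $f$ to a compactly supported function vanishing for $t<0$. On the line $\operatorname{Re}p=64$, the Laplace transform of $v$ is $e^{-p^{1/3}x}\tilde f(p)$. For every real $a$,
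\[
\|e^{(2-p^{1/3})x}\|_{H^a(\R_+)}\lesssim|p|^{(a-1/2)/3}.
\]
By Plancherel's theorem, $e^{2x}v\in L^2_tH^{n+3/2}\cap H^1_tH^{n-3/2}\subset C_tH^n$.
\end{proof}

\begin{lemma}\label{trace}
If $y_t+y_{xxx}=F$ on $\R$, with $F$ supported in $|x|\le1$, then for $n=0,1$
\[
\|y(0,\cdot)\|_{H^{(n+1)/3}(0,T)}\lesssim\|y(\cdot,0)\|_{H^n}+\|F\|_{L^2(0,T;H^{n-1})}.
\]
\end{lemma}
\begin{proof}
For $F=0$ this is the sharp Kato estimate \cite{KPV}, obtained from the substitution $\tau=\xi^3$. For zero initial data, take the Laplace transform in $t$. The Green function $E$ of $\p_x^3+1+i\tau$ satisfies $|E|\lesssim\langle\tau\rangle^{-2/3}$ and $|E'|\lesssim\langle\tau\rangle^{-1/3}$, which gives the claim.
\end{proof}

\subsection{Linear systems with rough coefficients}
\begin{lemma}\label{ode}
Let $W_0$ and $W$ be traceless $2\times2$ matrices, with $W_0$ constant, $|W_0|\le\lambda$, and $\|W\|_{B_\lambda}\le\e$ small.
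\begin{itemize}
\item[i.] The problem $\Psi'=(W_0+W)\Psi$, $\Psi(0)=\mathrm{Id}$, has a unique solution in $H^{\gamma+1/2}_{\rm loc}$, and $\det\Psi=1$. It depends analytically on $W_0$ and on $W\in H^{\gamma-1/2}_{\rm loc}$. On $[a,a+1/\lambda]$,
\[
\Psi(t)\Psi(a)^{-1}=e^{(t-a)W_0}+O(\e)\quad\text{in the norm of }A_\lambda.
\]
\item[ii.] Suppose that two such systems have solutions $\psi^1,\psi^2$ with $\psi^1(0)=\psi^2(0)$ and $|\psi^j(t)|\asymp e^{-\vartheta t}$ for $t\ge0$, where $\vartheta\asymp\lambda$. Then $|\Psi_1(t)\Psi_2(t)^{-1}|\lesssim1$ for $t\ge0$.
\end{itemize}
\end{lemma}
\begin{proof}
By scaling, let $\lambda=1$. Duhamel's formula is a contraction in $H^{\gamma+1/2}(a,a+1)$, which gives i.

For ii, take solutions $\chi^j$ with a common bounded initial value and $\det(\chi^j,\psi^j)=1$. Omitting $j$, write $\chi(k)=\chi_k^\perp+c_k\psi(k)$ at integer times, where $\chi_k^\perp\perp\psi(k)$. Then $|\chi_k^\perp|=|\psi(k)|^{-1}$, and i gives $|c_{k+1}-c_k|\lesssim e^{2\vartheta k}$. Hence $|\chi(t)|\lesssim e^{\vartheta t}$. Each entry of $\Psi_1\Psi_2^{-1}=(\chi^1,\psi^1)(\chi^2,\psi^2)^{-1}$ is a sum of products of an entry of a $\chi$ and an entry of a $\psi$, so it is bounded.
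\end{proof}

\section{Local well-posedness of the nonlinear problem}\label{sec4}
\subsection{The case $0\le s<1$}
We seek $u=U+v$, where
\begin{equation}\label{aug}
v=\mathcal L\big(f,G(U,v)\big),\qquad G(U,v)=-2\sigma\big((U+v)^3-U^3\big).
\end{equation}
We regard $(U,f)$ as a free variable in the linear space $\U_0\times\F_0$; in particular $U$ need not solve any equation. Let $\mathcal O_T$ be the set of pairs for which \eqref{aug} has a solution $v\in\V_0$ on $[0,T]$.

For a time interval $J$, put $[a]_J=\sup_j\|a\|_{L^4(J;L^\infty(I_j))}\lesssim\sup_j|a|_{0,j}$. Then
\begin{equation}\label{prod}
\|abc\|_{L^2(J\times I_j)}\le[a]_J[b]_J\|c\|_{L^\infty(J;L^2(I_j))}.
\end{equation}
Moreover, $[a]_J\to0$ as $|J|\to0$ in two cases: if $a\in\U_0$, by density of $\U_1\subset L^\infty$; and if $a$ is defined on $x>0$ and $|a|_{0,j}\to0$ as $j\to\infty$.

\begin{proposition}\label{augprop}
\begin{itemize}
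\item[i.] The set $\mathcal O_T$ is open. On it, $v$ is unique and is a $C^\infty$ function of $(U,f)$.
\item[ii.] Every $(U,f)$ restricts to an element of $\mathcal O_{T'}$ for some $T'>0$. Let $T^*\le T$ be the supremum of such times. If $[v]_{(t,T^*)}\to0$ as $t\uparrow T^*$, then $(U,f)\in\mathcal O_T$.
\item[iii.] Locally uniformly on $\mathcal O_T$, we have $\|v\|_{\V_1}\lesssim\|U\|_{\U_1}+\|f\|_{\F_1}$.
\end{itemize}
\end{proposition}
\begin{proof}
Consider the equation $y=y_0+\mathcal L(0,Qy)$, where $Q$ is a quadratic form in finitely many elements of $\U_0\cup\V_0$. Divide $[0,T]$ into intervals $J=(t_{k-1},t_k)$ on which their norms $[\cdot]_J$ are small. Lemma~\ref{airy}, causality and \eqref{prod} give
\begin{equation}\label{volt}
\|y\|_{\V_0(0,t_k)}\le\|y_0\|_{\V_0}+C\|y\|_{\V_0(0,t_{k-1})}+\tfrac12\|y\|_{\V_0(0,t_k)}.
\end{equation}
Thus $\|y\|_{\V_0}\lesssim\|y_0\|_{\V_0}$, and the equation is uniquely solvable by the method of continuity. This gives uniqueness in \eqref{aug}, and the implicit function theorem gives the rest of i.

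Suppose that $v$ is known on $[0,t_0]$, possibly with $t_0=0$, and put $v^0=\mathcal L(f,1_{t<t_0}G(U,v))$. Choose $\delta$ small in terms of $\|v^0\|_{\V_0}$, and then $J=(t_0,t_1)$ with $[U]_J+[v^0]_J\le\delta$. By \eqref{prod}, the map in \eqref{aug} is a contraction on the functions that equal $v$ on $[0,t_0]$ and lie within $\delta$ of $v^0$ in $\V_0(0,t_1)$. Under the hypothesis of ii, \eqref{volt} bounds $v$ in $\V_0$ up to $T^*$. By Lemma~\ref{airy}, $v$ then extends to $[0,T^*]$, and beyond it if $T^*<T$. This proves ii.

Finally, with $b_J=[U]_J+[v]_J$,
\[
\sup_je^j\|G(U,v)\|_{L^2(J;H^1(I_j))}\lesssim b_J^2\|v\|_{\V_1(J)}+b_J\|v\|_{\V_0}\|U\|_{\U_1}.
\]
If $(U,f)\in\U_1\times\F_1$, this keeps the Picard iterates bounded in $\V_1$, so $\V_1$ regularity propagates for a short time. The analogue of \eqref{volt} in $\V_1$ carries it to $T$ with the stated bound. By i, one partition works for a whole neighborhood.
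\end{proof}

\begin{proof}[Proof of Theorem~\ref{local} for $s\ge0$]
\step1{The parametrization.}
Let $U$ be the solution on the line whose initial value is the even extension of $u_0$. Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For any $U\in\U_0$, let $\mathcal TU=y(0,\cdot)$, where
\[
y_t+y_{xxx}=[\p_x^3,\chi]U-2\sigma\chi\p_x(U^3),\qquad y(\cdot,0)=\chi U(\cdot,0).
\]
For smooth solutions of mKdV, $\mathcal TU=U(0,\cdot)$. By Lemma~\ref{trace} and \eqref{prod}, $\mathcal T$ satisfies the hypotheses of Lemma~\ref{interp}(ii) from $(\U_0,\U_1)$ to $(H^{1/3},H^{2/3})$. For $s>1/2$, density gives $(\mathcal TU)(0)=u_0(0)$. Together with Proposition~\ref{line}, this shows that
\[
\mathcal P(d)=(U,\ h-\mathcal TU)
\]
is continuous from the $s$-compatible data into $\U_s\times\F_s$.

\step2{Test data.}
For test data, $U$ is Schwartz in $x$, and all derivatives of $f=h-U(0,\cdot)$ vanish at $t=0$. Extend $f$ and $v$ by zero to $t<0$. Time translation defines a smooth curve through $(U,f)$ in $\U_0\times\F_0$, and delaying $(U,f)$ delays $v$. By Proposition~\ref{augprop}(i), all time derivatives of $v$ lie in $\V_0$. The equation then shows that $U+v$ is a smooth solution of \eqref{mkdv}, as long as $v$ exists.

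\step3{Interpolation.}
Choose $T$ with $\mathcal P(d)\in\mathcal O_T$. Since $\mathcal O_T$ is open and $v$ depends continuously on $(U,f)$, the function $u=U+v$ has the approximation property of Definition~\ref{def}, and the same holds for nearby data. By Proposition~\ref{augprop} and Lemma~\ref{interp}(ii), the map $(U,f)\mapsto v$ is continuous from $\mathcal O_T\cap(\U_s\times\F_s)$ to $\V_s\subset C([0,T];H^s)$. By \cite{HKV}, $U$ also depends continuously on $u_0$ in $C([0,T];H^s)$.
\end{proof}

\begin{lemma}\label{cont}
Let $u$ be a smooth solution on $[0,T]$ with $\int_0^thw\le C_0$ for all $t\le T$. Then
\[
|u|_{0,j}^2\lesssim e^{-2j}+\int_0^\infty(1+\tanh(x-j))u_0^2\,dx,
\]
with a constant depending only on bounds for $T$, $C_0$ and $\|d\|_{\D_0}$. Consequently, a solution with test data remains smooth as long as $\int_0^thw$ is bounded.
\end{lemma}
\begin{proof}
The mass $M=\|u\|_2^2$ satisfies $M'+g^2=2hw-\sigma h^4$. So $M$ and $\|g\|_2$ are bounded. For $\Phi=1+\tanh(x-j)$,
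\[
\frac d{dt}\int\Phi u^2+3\int\Phi'u_x^2=\Phi(0)M'-2\Phi'(0)hg+\Phi''(0)h^2+\int(\Phi'''u^2+3\sigma\Phi'u^4).
\]
Also $\int\Phi'u^4\le M\|\sqrt{\Phi'}u\|_\infty^2\le\frac12\int\Phi'u_x^2+C\int\Phi u^2$. Gronwall's inequality gives the estimate. The last assertion follows from Proposition~\ref{augprop}(ii), since $[v]_J\le[u]_J+[U]_J$.
\end{proof}

\subsection{The case $-1/2<s<0$: a priori estimates}
For the rest of this section, fix $s\in(-1/2,0)$ and set
\[
\beta=s+\tfrac12,\qquad\alpha=\tfrac{s+1}3=\tfrac16+\tfrac\beta3,\qquad\gamma=\tfrac\beta6.
\]
Constants depend only on $s$, and $\e>0$ is small. Let $u$ be a smooth solution on $[0,T]$, with $h,g,w$ extended by zero outside $[0,T]$. Assume that
\begin{equation}\label{small}
\sup_{t\le T}\|u(t)\|_{H^s}+\|g\|_{H^{\alpha-1/3}}+\|w\|_{H^{\alpha-2/3}}+\|h\|_{\dot H^{1/6}}\le\e.
\end{equation}
Let $\hat\ell_\kappa=\phi(\tau/\kappa^3)\hat h$, where $\phi\in C_c^\infty(-2,2)$ is even and equals $1$ on $[-1,1]$. Write $\ell=\ell_1$, and put $\|f\|_{s,\kappa}^2=\int(\kappa^2+\xi^2)^s|\hat f|^2$.

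\begin{proposition}\label{apriori}
Under \eqref{small}, uniformly in $T$ and in dyadic $\kappa_0\ge1$,
\begin{gather}
\|u(T)\|_{H^s}^2+\|g\|_{H^{\alpha-1/3}}^2+\|w\|_{H^{\alpha-2/3}}^2
\lesssim\|u_0\|_{H^s}^2+\|h\|_{\dot H^\alpha}^2+\Big|\int\ell w\Big|,\label{ap1}\\
\|u(T)\|_{s,\kappa_0}^2\lesssim\|u_0\|_{s,\kappa_0}^2+\eta+\eta^2,\qquad
\eta^2:=\int(\kappa_0^3+|\tau|)^{2s/3}\langle\tau\rangle^{2/3}|\hat h|^2d\tau.\label{ap2}
\end{gather}
\end{proposition}
\begin{proof}
We first work at the single value $\zeta=\omega:=e^{i\pi/3}$. Note that $\omega^3=-1$ and $\omega^2=\omega-1$. Put $h^\sharp=h-\ell$ and
\begin{gather*}
H^2=\int\min(|\tau|^{2/3},|\tau|^{1/3})|\hat h|^2d\tau,\qquad N=\|u_0\|_B+\|u(T)\|_B,\\
\Theta=\|g\|_B+\|w\|_B,\qquad Y=H+N+\Theta\lesssim\e.
\end{gather*}

\step1{The equation on the boundary.}
The Sobolev and Bernstein inequalities give $\|\ell\|_3\lesssim\e$ and
\[
\|h^\sharp\|_{H^{1/6}}+\|\ell'\|_2+\|\ell\|_6+\|\ell\|_\M\lesssim H.
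\]
Since $\|\ell\|_4^2\le\|\ell\|_3\|\ell\|_6$ and $L^{1/(1-\gamma)}\subset B$, it follows that
\begin{equation}\label{quad}
\|\ell^2\|_A+\|\ell h\|_2+\|h^2\|_B\lesssim\e H.
\end{equation}
Write $\mu(t):=m(0,t)=\omega^2\ell+\nu$ and $\nu=\omega a+b$, with $a,b$ real. By \eqref{mt}, on $[0,T]$,
\begin{equation}\label{nu}
\nu'-\nu=-(\omega g+w)-\omega^2(h^\sharp+\ell')+\mathcal N,
\end{equation}
where $\mathcal N=-\sigma\big(2\omega h^2\mu+(\omega^2h-\omega g+w)\mu^2\big)$.

Extend $\nu$ by $\nu(0)e^t$ for $t<0$ and by $\nu(T)e^{T-t}$ for $t>T$. These tails have $H^1$ norm $O(H+N)$. Since $\|\nu\|_\infty\lesssim\e$, we have $\|\mu^2\|_A+\|\ell\mu\|_A\lesssim\e(\|\nu\|_A+H)$. With \eqref{quad}, this gives $\|\mathcal N\|_B\lesssim\e^2(\|\nu\|_A+H)$. Inverting $\p_t-1$ and using the same product bounds again, we obtain
\begin{equation}\label{Nest}
\|\nu\|_A\lesssim Y,\qquad\|\mathcal N\|_B\lesssim\e^2Y,\qquad\Big|\int\ell\mathcal N\Big|\lesssim\e^2Y^2.
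\end{equation}
Let $Z=\|\nu\|_{L^2(0,T)}$. Because $g$ and $w$ are real, \eqref{nu} also gives
\begin{equation}\label{lowtr}
\Theta^0:=\|\hat g\|_{L^2(-1,1)}+\|\hat w\|_{L^2(-1,1)}\lesssim Z+H+N+\e^2Y.
\end{equation}

\step2{A dissipation identity.}
Let $F=\frac2{\sqrt3}\operatorname{Im}\big(\bar\omega\int_0^\infty um\,dx\big)$. By \eqref{cons},
\[
F'=h(a+b)-g(\ell+a)+w(\ell-b).
\]
Write $\mathcal N=\omega\mathcal N_1+\mathcal N_2$ with $\mathcal N_i$ real. Then \eqref{nu} reads
\[
g=a-a'-h^\sharp-\ell'+\mathcal N_1,\qquad w=b-b'+h^\sharp+\ell'+\mathcal N_2.
\]
Hence $\mathcal E=F-\frac12(a^2+b^2)-\ell(a+b)$ satisfies
\begin{equation}\label{diss}
\mathcal E'+a^2+b^2=2\ell w+2h^\sharp a-2\ell'b-(a+\ell)\mathcal N_1-(b+\ell)\mathcal N_2.
\end{equation}

To see that $\mathcal E$ is coercive, let $y$ be the decaying solution of $y_{xxx}+y=u$ on $\R_+$ with $y(0)=0$. Then $(\p_x-\omega)^{-1}u=y_{xx}+\omega y_x+\omega^2y$ on $\R_+$. The quadratic part of $F$ is therefore
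\[
\int_0^\infty(y_{xxx}+y)(y-y_{xx})\,dx=\|y\|_{H^1}^2+\tfrac12y_x(0)^2+\tfrac12y_{xx}(0)^2.
\]
By \eqref{mest}, at $t=0$ and $t=T$ we have $(a,b)=(y_x(0),y_{xx}(0))+O(H+N^3)$, and so
\[
\mathcal E=\|y\|_{H^1}^2+O(HY+\e^2Y^2).
\]
Also $\|u\|_{H^{-2}(\R_+)}\lesssim\|y\|_{H^1}\lesssim\|u\|_B$. Integrating \eqref{diss} and using \eqref{Nest}, we arrive at
\begin{equation}\label{one}
\|u(T)\|_{H^{-2}(\R_+)}^2+Z^2\lesssim\|u_0\|_B^2+\Big|\int\ell w\Big|+HY+\e^2Y^2.
\end{equation}

\step3{Summation over scales.}
For dyadic $\kappa\ge1$, the solution $u^\kappa$ also satisfies \eqref{small}. Denote its quantities by $H_\kappa$, $N_\kappa$ and so on, and put $\|Y\|_*^2=\sum_{\kappa\ge\kappa_0}\kappa^{2\beta}Y_\kappa^2$. Since $3\gamma<\beta<1/2$, summing the Fourier weights gives
\begin{gather*}
\|N\|_*\asymp\|u_0\|_{s,\kappa_0}+\|u(T)\|_{s,\kappa_0},\qquad\|H\|_*\lesssim\min(\eta,\|h\|_{\dot H^\alpha}),\\
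\|\Theta\|_*^2\asymp\|\Theta^0\|_*^2\asymp\int(\kappa_0^3+|\tau|)^{2s/3}|\hat g|^2+(\kappa_0^3+|\tau|)^{2(s-1)/3}|\hat w|^2\,d\tau.
\end{gather*}
In particular $\|Y\|_*<\infty$.

Let $E$ be a reflection extension operator, bounded from $H^{-2}(\R_+)$ to $H^{-2}(\R)$ \cite[\S2.9]{Tri}. It commutes with dilations, so
\[
\sum_{\kappa\ge\kappa_0}\kappa^{2\beta}\|u^\kappa(\kappa^3T)\|_{H^{-2}(\R_+)}^2\gtrsim\|Eu(T)\|_{s,\kappa_0}^2\gtrsim\|u(T)\|_{s,\kappa_0}^2.
\]
Summing \eqref{lowtr} and \eqref{one} and absorbing the terms in $Y$, we obtain
\[
\|Y\|_*^2\lesssim\|u_0\|_{s,\kappa_0}^2+\|H\|_*^2+\Pi,\qquad\Pi=\sum_{\kappa\ge\kappa_0}\kappa^{2s}\Big|\int\ell_\kappa w\Big|.
\]
Now $\Pi\lesssim\int(\kappa_0^3+|\tau|)^{2s/3}|\hat h||\hat w|\lesssim\e\eta$, which proves \eqref{ap2}. For $\kappa_0=1$, writing $\ell_\kappa=\ell+(\ell_\kappa-\ell)$ gives $\Pi\lesssim|\int\ell w|+\|h\|_{\dot H^\alpha}\|w\|_{H^{\alpha-2/3}}$, which proves \eqref{ap1}.
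\end{proof}

We also need a localized identity. Let $\chi_L=\chi(x/L)$ for $L\ge1$, where $\chi$ decreases smoothly from $1$ on $[0,1]$ to $0$ on $[2,\infty)$. Take $\kappa=1$ in \eqref{laws} and integrate the term $Su_x$ by parts, using $S_x=D(u+S)$. Under \eqref{small}, this gives
\begin{equation}\label{kato}
\frac d{dt}\int_0^\infty(1-\chi_L)\rho+3\int_0^\infty|\chi_L'|Du^2=O(L^{-1}),\qquad D\ge\tfrac12.
\end{equation}

\subsection{The case $-1/2<s<0$: uniqueness of the unknown traces}
For the linear equation, the method of \cite{BFS} eliminates the unknown traces by evaluating a Laplace transform at the roots of $\zeta^3+p=0$. One of these roots approaches the imaginary axis, where $m$ is not under control. We reach it by means of a different function, which is holomorphic across that axis. The argument is modeled on Bennewitz's proof of the Borg--Marchenko theorem \cite{Ben}.

Let $(h,g,w)$ be real, supported in $t\ge0$, and of norm at most $\e$ in $H^\alpha\times H^{\alpha-1/3}\times H^{\alpha-2/3}$. Let $\mathsf T$ be the matrix in \eqref{lax} with $(u,u_x,\mathsf w)$ replaced by $(h,g,w)$. Throughout this subsection, $\operatorname{Im}\zeta\ge0$ and $\Lambda=1+|\zeta|^3$.

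We first remove the large term $\zeta^2h$. Define $c$ by $\hat c=\zeta^2(\zeta+i\langle\tau\rangle^{1/3})^{-3}\hat h$. Then
\[
|\hat c|\lesssim\frac{\Lambda^{2/3}|\hat h|}{\Lambda+|\tau|},\qquad
|\zeta^2\hat h-\zeta^3\hat c|\lesssim\Lambda^{2/3}\min\big(1,\langle\tau\rangle/\Lambda\big)^{1/3}|\hat h|.
\]
Rescaling time by $\Lambda$ and splitting $h$ as for \eqref{quad}, we find
\begin{equation}\label{cest}
\begin{gathered}
\|c\|_{\M_\Lambda}+\|c^2\|_{A_\Lambda}+\Lambda^{\beta/3}\|c\|_{H^{1/2-\gamma}}\lesssim\e,\\
\|c'\|_{B_\Lambda}+\|\zeta^2h-\zeta^3c\|_{B_\Lambda}+\|\zeta^2hc\|_{B_\Lambda}+\|\zeta h^2\|_{B_\Lambda}\lesssim\e.
\end{gathered}
\end{equation}
The substitution $\psi=e^{-c\mathsf K}\tilde\psi$ turns $\psi'=\mathsf T\psi$ into $\tilde\psi'=(-\frac{\zeta^3}2\mathsf J+W)\tilde\psi$, where
\begin{equation}\label{gauge}
-\tfrac{\zeta^3}2\mathsf J+W=-\Big(\big(\tfrac{\zeta^3}2+\sigma\zeta h^2\big)\mathsf J+(\zeta^2h+w)\mathsf L\Big)e^{-2c\mathsf K}+(c'-\zeta g)\mathsf K.
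\end{equation}
By \eqref{cest}, $\|W\|_{B_\Lambda}\lesssim\e$, so Lemma~\ref{ode} applies. Moreover, $W$ is holomorphic in $\zeta$, and $W(-\bar\zeta)=\mathsf L\overline{W(\zeta)}\mathsf L^{-1}$.

\begin{proposition}\label{uniq}
Let $(h,g_j,w_j)$, $j=1,2$, be as above, and let $m_0$ be holomorphic on $\Sigma$. Suppose that for all $\zeta\in\Sigma$ the solutions of $\psi'=\mathsf T_j\psi$, $\psi(0)=(m_0(\zeta),1)$, satisfy
\begin{equation}\label{weyl}
|\psi_1|\lesssim\e|\psi_2|,\qquad|\psi_2|\asymp|e^{\zeta^3t/2}|,\qquad t\ge0.
\end{equation}
If $\e$ is small enough, then $g_1=g_2$ and $w_1=w_2$.
\end{proposition}
\begin{proof}
We work with the systems \eqref{gauge}, for which \eqref{weyl} persists. Let $\mu_j$ be the ratio $\tilde\psi_1/\tilde\psi_2$ for the $j$-th system. Then $\mu_1(0)=\mu_2(0)$ and
\begin{equation}\label{muj}
\mu_j'+\zeta^3\mu_j=(W_j)_{12}+2(W_j)_{11}\mu_j-(W_j)_{21}\mu_j^2.
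\end{equation}
By Lemma~\ref{ode}(i), $\|\mu_j\|_{\M_\Lambda}\lesssim\e$ on $t\ge0$.

Let $\Omega=\{\pi/4\le\arg\zeta\le3\pi/4\}$. On $\Omega\cap\Sigma$ we have $-\operatorname{Re}\zeta^3\asymp\Lambda$. There we may solve \eqref{muj} backward from $t=\infty$, which gives $\|\mu_j\|_{A_\Lambda}\lesssim\e$.

Put $f_1=e^{-t}(g_1-g_2)$, $f_2=e^{-t}(w_1-w_2)$ and
\[
\mathfrak d=\sup_{\lambda\ge1}\lambda^{\beta/3}\big(\lambda^{1/3}\|f_1\|_{B_\lambda}+\|f_2\|_{B_\lambda}\big)<\infty.
\]
Since $3\gamma<\beta<1/2$,
\begin{equation}\label{blocks}
\mathfrak d\asymp\sup_{\lambda\ge1}\lambda^{\beta/3-1/2}\big\|\lambda^{1/3}|\hat f_1|+|\hat f_2|\big\|_{L^2(\lambda\le\langle\tau\rangle\le2\lambda)}.
\end{equation}
We shall prove that $\mathfrak d\lesssim\e\mathfrak d$.

\step1{Crossing the imaginary axis.}
Let $R=\Psi_1\Psi_2^{-1}$. By Lemma~\ref{ode}(ii), $|R|\lesssim1$ on $\Omega\cap\Sigma$ and, by symmetry, on its image under $\zeta\mapsto-\bar\zeta$. By Lemma~\ref{ode}(i), $|R|\lesssim e^{t/2}$ for $|\zeta|\le1/4$, and $|R|\lesssim e^{C\Lambda t}$ everywhere. The remaining sector has opening $\pi/6<\pi/3$. The Phragm\'en--Lindel\"of principle thus gives $|R|\lesssim e^{t/2}$ on all of $\Omega$. Define
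\begin{align*}
X&=1_{t>0}\,e^{-t}(R-\mathrm{Id}),&n_1(\zeta)&=\|X_{12}\|_{A_\Lambda},&&\zeta\in\Omega,\\
\nu&=1_{t>0}\,e^{-t}(\mu_1-\mu_2),&n_2(\zeta)&=\|\nu\|_{A_\Lambda},&&\zeta\in\Sigma.
\end{align*}
Summing the local bounds of Lemma~\ref{ode}(i) gives $n_i\lesssim\Lambda^{1/2}$. By symmetry, $\|X_{21}\|_{A_\Lambda}=n_1(-\bar\zeta)$.

\step2{The difference equations.}
Let $\varphi=\int_0^t(W_1-W_2)_{11}$. By \eqref{gauge}, $\varphi'=(w_1-w_2)\big(2\sigma c+O_{A_\Lambda}(\e)\big)$. Pair $c\in H^{1/2-\gamma}$ with $B$, and the remainder with $B_\Lambda$. With \eqref{cest}, this gives
\[
\|\varphi\|_{\M_\Lambda}\lesssim\e,\qquad\|e^{-t}\varphi\|_{\M_\Lambda}\lesssim\e\Lambda^{-\beta/3}\mathfrak d.
\]
The equation for $R_{11}$ integrates to
\[
X_{11}=e^{-t}(e^\varphi-1)+e^\varphi\int_0^te^{t'-t}e^{-\varphi}\big((W_1)_{12}X_{21}-(W_2)_{21}X_{12}\big)dt'.
\]
The integral is bounded through the pairing of $A_\Lambda$ with $B_\Lambda$, and its integrand lies in $B_\Lambda$. Treating $X_{22}$ in the same way, we get
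\[
\|X\|_{\M_\Lambda}\lesssim n_1(\zeta)+n_1(-\bar\zeta)+\Lambda^{-\beta/3}\mathfrak d.
\]
The equation for $R_{12}$ and the difference of the equations \eqref{muj} take the form
\begin{equation}\label{diff}
\begin{aligned}
(\p_t+1+\zeta^3)X_{12}&=-(\zeta f_1+f_2)+E_1,&&\zeta\in\Omega,\\
(\p_t+1+\zeta^3)\nu&=-(\zeta f_1+f_2)+E_2,&&\zeta\in\Sigma.
\end{aligned}
\end{equation}
Here $E_1=(W_1X-XW_2)_{12}+f_2\,O_{\M_\Lambda}(\e)$. Each term of $E_2$ is either an entry of $W_j$ times $\nu$ times a bounded multiplier, or $\zeta f_1$ or $f_2$ times a multiplier of size $O(\e)$. Hence
\begin{equation}\label{err}
\begin{aligned}
\|E_1\|_{B_\Lambda}&\lesssim\e\big(n_1(\zeta)+n_1(-\bar\zeta)+\Lambda^{-\beta/3}\mathfrak d\big),\\
\|E_2\|_{B_\Lambda}&\lesssim\e\big(n_2(\zeta)+\Lambda^{-\beta/3}\mathfrak d\big).
\end{aligned}
\end{equation}
Since $R$ maps the solution $\tilde\psi$ of the second system to that of the first,
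\[
X_{12}-\nu=\mu_1\mu_2X_{21}+\mu_1X_{22}-\mu_2X_{11}.
\]
Therefore
\begin{equation}\label{glue}
|n_1(\zeta)-n_2(\zeta)|\lesssim\e\|X\|_{\M_\Lambda},\qquad\zeta\in\Omega\cap\Sigma.
\end{equation}

\step3{Estimate of $n_1$ and $n_2$.}
Let $p(\tau,\zeta)=1+i\tau+\zeta^3$, and let $\Delta_\zeta$ be the disc of center $\zeta$ and radius $|\zeta|/10$. For $|\zeta|\ge1/2$, the average of $\log|p(\tau,\cdot)|$ over $\Delta_\zeta$ is at least $\log(\Lambda+|\tau|)-C$. Subharmonicity and Jensen's inequality then give, for every holomorphic $\Phi$,
\begin{equation}\label{div}
(\Lambda+|\tau|)^2|\Phi(\zeta)|^2\lesssim\frac1{|\Delta_\zeta|}\int_{\Delta_\zeta}|p(\tau,\cdot)\Phi|^2.
\end{equation}
The following three cases cover $\Omega$ and $\Sigma$.
\begin{itemize}
\item[i.] If $|\zeta|\le1/2$, or $\arg\zeta\le\pi/12$, or $\arg\zeta\ge2\pi/3$, then $|p|\gtrsim\Lambda+|\tau|$. We invert \eqref{diff} directly.
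\item[ii.] Otherwise, if $\arg\zeta\ge\pi/3$, then $\Delta_\zeta\subset\Omega$, and we bound $n_1$ by applying \eqref{div} to $\hat X_{12}(\tau,\cdot)$. Where $n_2$ is defined, we bound it by \eqref{glue}.
\item[iii.] In the remaining case $\Delta_\zeta\subset\Sigma$, and we bound $n_2$ by applying \eqref{div} to $\hat\nu(\tau,\cdot)$. Where $n_1$ is defined, we bound it by \eqref{glue}.
\end{itemize}
Let $\Xi_k$ be the supremum of $n_1$ and $n_2$ over $2^k\le\Lambda<2^{k+1}$. We have shown that
\[
\Xi_k\le C2^{-k\beta/3}\mathfrak d+C\e\max_{|k'-k|\le1}\Xi_{k'}.
\]
Since $\Xi_k\lesssim2^{k/2}$, iteration gives $\Xi_k\lesssim2^{-k\beta/3}\mathfrak d$. By \eqref{err}, $\|E_i\|_{B_\Lambda}\lesssim\e\Lambda^{-\beta/3}\mathfrak d$.

\step4{Evaluation at the roots.}
Let $\zeta_\tau$ be the root of $p(\tau,\cdot)$ with argument in $(\pi/6,\pi/2)$. The disc $\Delta_{\zeta_\tau}$ lies in $\Omega$ or in $\Sigma$. For the corresponding $i$, \eqref{diff} gives
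\[
b(\tau):=\zeta_\tau\hat f_1(\tau)+\hat f_2(\tau)=\hat E_i(\tau,\zeta_\tau).
\]
By \eqref{diff}, $\hat E_i(\tau,\cdot)$ is holomorphic. The mean value inequality on $\Delta_{\zeta_\tau}$ and Fubini's theorem therefore yield
\[
\lambda^{-1/2}\|b\|_{L^2(\lambda\le\langle\tau\rangle\le2\lambda)}\lesssim\e\lambda^{-\beta/3}\mathfrak d.
\]
Because $f_1$ and $f_2$ are real, $b(\tau)-\overline{b(-\tau)}=(\zeta_\tau-\overline{\zeta_{-\tau}})\hat f_1(\tau)$, and $|\zeta_\tau-\overline{\zeta_{-\tau}}|\asymp\langle\tau\rangle^{1/3}$. So $b$ controls both $\langle\tau\rangle^{1/3}\hat f_1$ and $\hat f_2$. By \eqref{blocks}, $\mathfrak d\lesssim\e\mathfrak d$, and hence $\mathfrak d=0$.
\end{proof}

\begin{lemma}\label{bm}
Let $u_1,u_2$ be real, small in $B$, and supported in $x\ge0$. If $m[u_1](0,\zeta)=m[u_2](0,\zeta)$ for all $\zeta\in\Sigma$, then $u_1=u_2$.
\end{lemma}
\begin{proof}
The system $\psi_x=\mathsf X\psi$ has the solution $(m,1)\exp(-\zeta x/2-\sigma\int_0^xum)$, whose size is comparable to $|e^{-\zeta x/2}|$. By Lemma~\ref{ode}, the quotient $R=\Psi_1\Psi_2^{-1}$ of the two fundamental matrices is entire of exponential type in $\zeta$ and bounded on $\Sigma$. By symmetry it is bounded on $\pm\Sigma$ and $\pm\bar\Sigma$. The theorems of Phragm\'en--Lindel\"of and Liouville show that $R$ does not depend on $\zeta$. In the identity $R_x=\mathsf X_1R-R\mathsf X_2$, the coefficient of $\zeta$ forces $R$ to be diagonal. The diagonal part then gives $R=\mathrm{Id}$, and the off-diagonal part gives $u_1=u_2$.
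\end{proof}

\subsection{The case $-1/2<s<0$: convergence}
As in \cite{KV,HKV}, strong convergence comes from equicontinuity and tightness.

\begin{proposition}\label{conv}
There is $\delta>0$ with the following property. Let $u_n$ be smooth solutions on $[0,\infty)$ whose data converge in $\D_s$ and have norm at most $\delta$. Then $u_n$ converges in $C([0,T];H^s)$ for every $T$.
\end{proposition}
\begin{proof}
Under \eqref{small} we have $|\int\ell w|\lesssim\e\|h\|_2$. If $\delta$ is small, \eqref{ap1} and a continuity argument show that every $u_n$ satisfies \eqref{small} for all $T$.

Fix $T$. The functions $1_{[0,t]}h_n$, $t\le T$, form a precompact set in $H^\alpha$. By \eqref{ap2}, $\|u_n(t)\|_{s,\kappa_0}\to0$ as $\kappa_0\to\infty$, uniformly in $n$ and $t\le T$. By \eqref{kato}, the functions $\theta_n(t)$ are tight in $L^2(\R_+)$. Hence $u_n(t)=\p_x\theta_n-S_n$ is tight in $H^{-1}(\R_+)$. It follows that $\{u_n(t):n\ge1,\ t\le T\}$ is precompact in $H^s$.

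Along a subsequence, $(g_n,w_n)$ converges weakly in $H^{\alpha-1/3}\times H^{\alpha-2/3}$, hence strongly in $H^{\gamma-1/2}_{\rm loc}$. Let $\psi^n$ solve $\psi'=\mathsf T_n\psi$ with initial value $(m[u_n(0)](0,\zeta),1)$. By \eqref{mt} and \eqref{cons},
\[
\frac{\psi^n_1}{\psi^n_2}=m[u_n(t)](0,\zeta),\qquad
\psi_2^n=\exp\Big(\frac{\zeta^3t}2+\sigma\Big[\int_0^\infty u_n\,m[u_n]\,dx\Big]_0^t\Big).
\]
So $\psi^n$ satisfies \eqref{weyl}. By Lemma~\ref{ode}(i), it converges locally uniformly in $t$ to the solution of the limit system, which also satisfies \eqref{weyl}. By Proposition~\ref{uniq}, this limit does not depend on the subsequence. Therefore the whole sequence $m[u_n(t)](0,\zeta)$ converges uniformly on $[0,T]$, for every $\zeta\in\Sigma$.

If $u_n$ were not Cauchy, there would be times $t_k\to t$ and indices $n_k,n_k'\to\infty$ such that $u_{n_k}(t_k)$ and $u_{n_k'}(t_k)$ have different limits in $H^s$. These limits would have the same function $m(0,\cdot)$, contradicting Lemma~\ref{bm}.
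\end{proof}

\begin{proof}[Proof of Theorem~\ref{local} for $s<0$]
Take test data in a ball of $\D_s$ and rescale by $\lambda\ge1$. Multiply $h^\lambda$ by a smooth cutoff $\chi(t)$ equal to $1$ on $[0,1]$. Then
\[
\|u_0^\lambda\|_{H^s}+\|\chi h^\lambda\|_{H^\alpha}\lesssim\lambda^{-\beta}\|d\|_{\D_s},
\]
and the left side is at most $\delta$ for large $\lambda$. As above, \eqref{small} holds as long as the smooth solution exists. Since $\chi h^\lambda$ is smooth and $2/3-\alpha<1/2$, the pairing $\int_0^t\chi h^\lambda w$ stays bounded. By Lemma~\ref{cont}, the smooth solution is global.

Proposition~\ref{conv} now gives the convergence required in Definition~\ref{def}, with $T=\lambda^{-3}$. Interlacing two approximating sequences shows that the limit is the same for both. A diagonal argument gives continuous dependence.
\end{proof}

\section{Global well-posedness of the nonlinear problem}\label{sec5}
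Under rescaling, $\|h^\lambda\|_2$ grows like $\lambda^{1/2}$, so the bound for $\int\ell w$ used above does not reach long times. We replace it by a scale-invariant one, which comes from the conservation law for $S$.

\begin{lemma}\label{pump}
Under \eqref{small}, $|\int\ell w|\lesssim\|h\|_{\dot B^{2/3}_{1,1}}$, uniformly in $T$.
\end{lemma}
\begin{proof}
Let $\kappa=1$ and $f\in W^{1,1}(\R)$. By \eqref{theta} and \eqref{laws},
\[
w=-\frac d{dt}\Big(\theta(0,t)+\int_0^\infty\chi_LS\Big)+\int_0^\infty\chi_L'\mathcal I.
\]
The expression in parentheses is $O(L^{1/2})$. Integrating by parts,
\[
\int\chi_L'\mathcal I=-\int\chi_L''(\theta+Du)+\sigma\int\chi_L'(6Su^2+4S^2u)
=O\Big(L^{-1}+\int|\chi_L'|u^2\Big).
\]
Multiplying \eqref{kato} by $|f|$ and integrating in time gives
\[
\int_0^T|f|\int|\chi_L'|u^2\lesssim\|f'\|_1+L^{-1}\|f\|_1.
\]
Hence $|\int fw|\lesssim L^{1/2}\|f'\|_1+L^{-1}\|f\|_1$.

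Apply this to the Littlewood--Paley piece $f$ of $\ell$ at frequency $\Lambda\lesssim1$, with $L\asymp\Lambda^{-2/3}$. The right side is $O(\Lambda^{2/3}\|f\|_1)$, and summing over $\Lambda$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Fix $T$, and assume without loss that $r<1$. Let $s_0=s$ if $s<0$, and $s_0=-1/4$ otherwise. We use the estimates above with exponent $s_0$, so that $\alpha=(s_0+1)/3$. Choose test data $(u_{0,n},h_n)\to d$ in $\D_{s_-}$, where $h_n$ is a mollification of $1_{[1/n,n]}h$.

\step1{A uniform bound.}
The $h_n$ are uniformly bounded, and $\|h_n(\cdot+y)-h_n\|_{L^1(0,T)}\lesssim|y|^r$. For every interval $J\subset[0,T]$, it follows that
\[
\|1_Jh_n\|_{\dot H^{1/6}}\lesssim\|1_Jh_n\|_{\dot B^{2/3}_{1,1}}\lesssim\int_\R\min(|J|,|y|^r)\,|y|^{-5/3}dy\lesssim|J|^{1-2/(3r)}.
\]
Both norms are invariant under $h\mapsto h^\lambda$. Divide $[0,T]$, independently of $n$, into finitely many intervals on which the last quantity is much smaller than $\e^2$.

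Suppose that $u_n$ is bounded in $H^{s_0}$ at the left end of one of these intervals. Rescale so that this bound and $\|1_Jh_n\|_{\dot H^\alpha}$ become much smaller than $\e$. Then \eqref{ap1}, Lemma~\ref{pump} and a continuity argument give \eqref{small} on the rescaled interval, as long as $u_n$ exists. By Lemma~\ref{cont}, it exists throughout. By induction, $u_n$ exists on $[0,T]$ and
\begin{equation}\label{unif}
\sup_{t\le T}\|u_n(t)\|_{H^{s_0}}+\|1_{[0,T]}w_n\|_{H^{\alpha-2/3}}\le C_*,
\end{equation}
with $C_*$ independent of $n$.

\step2{The case $s<0$.}
Interlace any other approximating sequence with this one. The local argument applies from any time at which the sequence converges in $H^s$, on an interval whose length depends only on $C_*$ and $\|h\|_{H^\alpha}$. By \eqref{unif}, finitely many such steps cover $[0,T]$. Continuous dependence again follows by a diagonal argument.

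\step3{The case $s\ge0$.}
The $h_n$ are bounded in $H^{2/3-\alpha}$. By \eqref{unif}, $\int_0^th_nw_n$ is therefore uniformly bounded, and the estimate of Lemma~\ref{cont} holds uniformly in $n$. By Proposition~\ref{augprop}(i), it passes to $u=U+v$ on every interval $[0,T']$ with $T'<T^*$. Hence $[v]_{(t,T^*)}\to0$ as $t\uparrow T^*$, and Proposition~\ref{augprop}(ii) gives $\mathcal P(d)\in\mathcal O_T$. The interpolation step in the proof of Theorem~\ref{local} now applies on all of $[0,T]$.
\end{proof}

\section{Concluding remarks}\label{sec6}
Theorems~\ref{local} and~\ref{global} give the Dirichlet problem on the right half-line the same regularity threshold as the Cauchy problem on the line.

The local result uses only the natural boundary regularity $H^{(s+1)/3}$. The global result needs $h\in H^r$ with $r>2/3$, in Lemma~\ref{pump}, and we have not removed this assumption. We have also left out $s=1/2$, where the compatibility condition is of Lions--Magenes type. Bounded intervals and star graphs are not covered either; there a wave can meet the boundary more than once.

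\appendix
\section{A local nonlinear interpolation lemma}
The following is a local form of the argument in \cite{Tar,BS,CPS}; see also \cite{ABITZ}. Let $A_1\subset A_0$ and $B_1\subset B_0$ be Banach spaces with continuous embeddings and $K$-functionals $K_A$, $K_B$. Let $0<s<1$, let $\mathcal O\subset A_0$ be open, and let $\mathcal S:\mathcal O\to B_0$ be continuous.

\begin{lemma}\label{interp}
The map $\mathcal S$ is continuous from $\mathcal O\cap A_s$ to $B_s$ under either of the following conditions.
\begin{itemize}
\item[i.] For small $\eta$, and locally uniformly in $V\in\mathcal O\cap A_s$, we have $K_B(\eta,\mathcal SV)\lesssim K_A(\eta,V)+\eta$.
\item[ii.] On a neighborhood of each point of $\mathcal O$, the map $\mathcal S$ is Lipschitz from $A_0$ to $B_0$ and satisfies $\|\mathcal SV\|_{B_1}\lesssim1+\|V\|_{A_1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume i, and let $V_n\to V$ in $A_s$. For small $\eta$,
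\[
K_B(\eta,\mathcal SV_n-\mathcal SV)\lesssim K_A(\eta,V)+K_A(\eta,V_n-V)+\eta.
\]
We use this on $(0,\delta)$ in the integral that defines the $B_s$ norm. The part over $(\delta,\infty)$ is $O(\delta^{-s}\|\mathcal SV_n-\mathcal SV\|_{B_0})$. Letting $n\to\infty$ and then $\delta\to0$ proves the claim.

Assume ii, and choose $V^\eta\in A_1$ with
\[
\|V-V^\eta\|_{A_0}+\eta\|V^\eta\|_{A_1}\le2K_A(\eta,V)\lesssim\eta^s\|V\|_{A_s}.
\]
For small $\eta$, $V^\eta$ lies in the given neighborhood. The splitting $\mathcal SV=(\mathcal SV-\mathcal SV^\eta)+\mathcal SV^\eta$ then yields i.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABITZ} T. Alazard, N. Burq, M. Ifrim, D. Tataru, C. Zuily, \emph{Nonlinear interpolation and the flow map of quasilinear equations}, arXiv:2410.06909.
\bibitem{Ben} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. 218 (2001).
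\bibitem{BL} J. L. Bona, L. Luo, \emph{A generalized Korteweg--de Vries equation in a quarter plane}, Contemp. Math. 221 (1999).
\bibitem{BS} J. L. Bona, R. Scott, \emph{Solutions of the Korteweg--de Vries equation in fractional order Sobolev spaces}, Duke Math. J. 43 (1976).
\bibitem{BSZ} J. L. Bona, S.-M. Sun, B.-Y. Zhang, \emph{A non-homogeneous boundary-value problem for the Korteweg--de Vries equation in a quarter plane}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem{BFS} A. Boutet de Monvel, A. S. Fokas, D. Shepelsky, \emph{The mKdV equation on the half-line}, J. Inst. Math. Jussieu 3 (2004).
\bibitem{CPS} R. de A. Capistrano--Filho, H. Parada, J. S. da Silva, \emph{A nonhomogeneous boundary-value problem for the nonlinear KdV equation on star graphs}, arXiv:2512.15307.
\bibitem{Cav} M. Cavalcante, \emph{Local well-posedness for the KdV equation on the half-line at the critical regularity $H^{-3/4}$}, arXiv:2609.28009.
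\bibitem{CCT} M. Christ, J. Colliander, T. Tao, \emph{Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations}, Amer. J. Math. 125 (2003).
\bibitem{CK} J. Colliander, C. E. Kenig, \emph{The generalized Korteweg--de Vries equation on the half line}, Comm. Partial Differential Equations 27 (2002).
\bibitem{HKV} B. Harrop-Griffiths, R. Killip, M. Vi\c san, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12 (2024).
\bibitem{Hol} J. Holmer, \emph{The initial-boundary value problem for the Korteweg--de Vries equation}, Comm. Partial Differential Equations 31 (2006).
\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem{KPV} C. E. Kenig, G. Ponce, L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993).
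\bibitem{KPV2} C. E. Kenig, G. Ponce, L. Vega, \emph{On the ill-posedness of some canonical dispersive equations}, Duke Math. J. 106 (2001).
\bibitem{KV} R. Killip, M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).
\bibitem{KVZ} R. Killip, M. Vi\c san, X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
\bibitem{KT} H. Koch, D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018).
\bibitem{LM} J.-L. Lions, E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications I}, Springer, 1972.
\bibitem{Sak} A. Sakhnovich, \emph{Evolution of Weyl functions and initial-boundary value problems}, arXiv:1507.08796.
\bibitem{Tar} L. Tartar, \emph{Interpolation non lin\'eaire et r\'egularit\'e}, J. Funct. Anal. 9 (1972).
\bibitem{Tri} H. Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983.
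\end{thebibliography}
\end{document}
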